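\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[textwidth=165mm,textheight=230mm,hcentering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{introdefinition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\h}{\mathfrak h}
\newcommand{\Alg}{\mathfrak A}
\newcommand{\Spin}{\mathfrak S}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Test}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
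\newcommand{\nb}{\mathsf n}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}{\z@}{.5\linespacing\@plus.7\linespacing}{-.5em}{\normalfont\bfseries}}
\makeatother

\begin{document}

\title[Approach to Equilibrium in Spin--Boson Lattices]{Approach to Equilibrium in Infinite Spin--Boson Lattices at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a quantum spin system on $\Z^d$ with a translation-invariant finite-range interaction, in which every site is linearly coupled to thermal Bose fields of its own. The spins start in an arbitrary translation-invariant state. Under an algebraic condition that rules out conserved spin observables, we prove that every limit point of the Hamiltonian evolution, as $t\to\infty$, is a KMS state of the coupled system at the temperature of the fields. This holds in every dimension, at every positive temperature and at every non-zero coupling, for sub-Ohmic, Ohmic and super-Ohmic fields. For chains, the state converges to the thermodynamic limit of the finite-volume equilibrium states. The result is a Hamiltonian quantum counterpart of Holley's theorem on stochastic Ising models. The proof uses the fact that the fields evolve freely up to bounded displacements. An entropy estimate shows that the outgoing fields eventually satisfy the KMS condition, as the incoming ones do, and the displacement between the two carries this condition to the spins.
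\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A spin--boson lattice is an infinite quantum spin system whose sites are coupled to independent Bose fields. Its Hamiltonian is the formal sum
\begin{equation}\label{eq:H}
H=\sum_{Z\subset\Z^d}\Phi(Z)+\sum_{x\in\Z^d}\sum_{l=1}^m\Big(\dd\Gamma_{x,l}(\Upsilon)+B_{x,l}\,\phi_{x,l}(g_l)\Big).
\end{equation}
Here $\Phi$ is a translation-invariant finite-range interaction between spins with $q$ levels, and $B_{x,l}$ is the copy at the site $x$ of a self-adjoint $q\times q$ matrix $B_l$. The field $\phi_{x,l}$ has one-particle Hamiltonian $\Upsilon$ and form factor $g_l$. The best known example is the dissipative transverse-field Ising model \cite{WVTC05}, an interacting array of the two-level systems of \cite{LCD87}.

Prepare the fields in equilibrium at inverse temperature $\beta$, and the spins in any translation-invariant state. Thermodynamics predicts that the coupled system tends to equilibrium at the same temperature. This is a problem of \emph{approach} to equilibrium. It differs from \emph{return} to equilibrium, which concerns states that are normal with respect to a given equilibrium state. Our initial state has an excess of free energy proportional to the volume, and it need not be normal with respect to any equilibrium state. The evolution is therefore not governed by the spectrum of one Liouvillean. Moreover, phase transitions prevent us from expecting a unique limit in general.

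For classical spins with a stochastic dynamics, the answer was given by Holley \cite{Hol71}: starting from a translation-invariant measure, all limit points of the Glauber dynamics are Gibbs measures. We prove the same statement for the Hamiltonian dynamics \eqref{eq:H}, with no weak-coupling limit, no Markov approximation and no small parameter.

Our starting point is the description of spin--boson dynamics given by Metraud \cite[Theorems~2 and~5]{Met26}. The Heisenberg evolution of a field is the free one plus a \emph{bounded} displacement, which is an integral of evolved spin observables. This description does not depend on the representation, and it yields asymptotic Weyl operators as limits in norm. Both features matter here, because the evolved states and their limit points live in different representations. The proof has three parts.
\begin{enumerate}
\item[(a)] The incoming fields satisfy the KMS condition against all observables, because the fields were prepared in equilibrium.
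\item[(b)] At late times, the outgoing fields do too. Otherwise, resetting some of the emitted modes to their thermal state would lower the free energy density by a fixed amount, and this could be repeated indefinitely.
\item[(c)] An outgoing field differs from the corresponding incoming field by a time average of a coupling matrix. The observables which satisfy the KMS condition form an algebra, and it follows that this algebra contains everything.
\end{enumerate}

\paragraph{Plan.}
Section~\ref{sec:main} defines the model and states the results. Section~\ref{sec:dyn} constructs the dynamics and the asymptotic fields, and Section~\ref{sec:entropy} contains the entropy estimates. Parts (a) and (b) are proved in Section~\ref{sec:fields}, and part (c) in Section~\ref{sec:kms}. Appendix~\ref{app:entropy} lists the properties of the relative entropy that we use.

\paragraph{Relation to previous work.}
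Return to equilibrium for a confined system coupled to a Bose field is proved in \cite{JP96,BFS00,DJ03,FM04,DRK11}. There the coupling must be smaller than a constant which depends on the confined system, so that these results do not pass to the thermodynamic limit. Spectral results at arbitrary coupling are surveyed in \cite{Mol14}, and confined classical systems are treated at arbitrary coupling in \cite{JP98}. For infinite translation-invariant quantum systems, long-time limits are understood for quasi-free dynamics \cite{LR72,Rob73}. For interacting dynamics, Jak\v si\'c, Pillet and Tauber \cite{JPT24} derive structural constraints on the approach to equilibrium, but do not prove that it occurs. Relaxation of interacting quantum spins has mostly been studied for Markovian generators, such as those arising in the weak-coupling limit \cite{Dav74}, see for instance \cite{KB16}. To our knowledge, approach to equilibrium has not been proved before for an infinite, interacting system of the form \eqref{eq:H}, even at weak coupling or high temperature.

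Several ingredients are borrowed. The use of a finite free energy density is due to Holley \cite{Hol71}. For finite quantum systems with Lindblad dynamics, small entropy production is related to approximate detailed balance in \cite{BCV25}. The relation between incoming and outgoing fields is the input--output relation of \cite{GC85}. Lemma~\ref{lem:many} combines Marton's use of the chain rule and of Pinsker's inequality \cite{Mar86} with the construction behind the Weyl--von Neumann theorem \cite[Sect.~X.2]{Kat76}. The uniqueness of equilibrium for chains follows Araki \cite{Ara75}.

\section{Main Results}\label{sec:main}

\subsection{Spin--Boson Lattices and Their Equilibrium States}

Fix $\beta\in(0,\infty)$. Let $\h\doteq L^2((0,\infty),\dd\omega)$, with scalar product antilinear in the first argument. Let $\Upsilon$ be the multiplication by $\omega$, and set
\[
u_t\doteq e^{it\Upsilon},\qquad \nu(\omega)\doteq(e^{\beta\omega}-1)^{-1},\qquad \mathcal Q\doteq\{f\in\h:\nu^{1/2}f\in\h\},\qquad \D\doteq C_c^\infty((0,\infty)).
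\]
In the Araki--Woods representation \cite{AW63}, the fields $\phi(f)=a(f)+a^*(f)$, $f\in\mathcal Q$, satisfy $[\phi(f),\phi(f')]=2i\Im\langle f,f'\rangle$. The Weyl operators $W(f)\doteq e^{i\phi(f)}$ generate a factor $\mathcal R$, and those with $f\in\D$ already generate it. The thermal state
\[
\mu(W(f))=\exp\big(-\tfrac12\langle f,(1+2\nu)f\rangle\big)
\]
is faithful and normal on $\mathcal R$, and it is $\beta$-KMS for the free evolution $W(f)\mapsto W(u_tf)$.

For a finite set $\Lambda\subset\Z^d$, let $\M_\Lambda$ be the von Neumann tensor product, over $x\in\Lambda$, of copies of $M_q\otimes\mathcal R^{\otimes m}$. The algebra of observables $\Alg$ is the $C^*$-inductive limit of the $\M_\Lambda$, and $\Spin\subset\Alg$ is the $*$-algebra of local spin observables. A state of $\Alg$ is \emph{locally normal} if it is normal on every $\M_\Lambda$. We label the fields by $j=(x,l)$, we write $g_j\doteq g_l$, and we set $\delta_\Phi(A)\doteq i\sum_Z[\Phi(Z),A]$ for local $A$.

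Throughout, the form factors satisfy the following assumption.
\begin{enumerate}
\item[(F)] Each $g_l$ belongs to $\mathcal Q$, is smooth on $(0,\infty)$, and vanishes nowhere.
\end{enumerate}
It covers the spectral densities $|g_l(\omega)|^2=\alpha\,\omega^se^{-\omega/\omega_c}$ for all $\alpha,s,\omega_c>0$.

An assumption on the spins is needed too. For instance, if $m=1$ and $B_{x,1}$ commutes with the interaction, then $B_{x,1}$ is conserved. Let $s^1,s^2,s^3$ be the Pauli matrices. We assume that one of the following holds.
\begin{enumerate}
\item[(G1)] The centre of the real Lie algebra generated by $iB_1,\dots,iB_m$ consists of scalars, and $\Spin$ is the only $\delta_\Phi$-invariant unital $*$-subalgebra of $\Spin$ that contains all the $B_j$.
\item[(G2)] $q=2$, $m=1$ and $B_1=s^3$. The interaction is the sum of a field $\varepsilon\sum_xs^1_x$, with $\varepsilon\neq0$, and of terms $\Phi'(Z)$ which commute with $\sum_{x\in Z}s^3_x$.
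\end{enumerate}

The Hamiltonian \eqref{eq:H} defines a group $(\tau_t)_{t\in\R}$ of automorphisms of $\Alg$, constructed in Section~\ref{sec:dyn}. For $X\in\Alg$ and $h\in L^1(\R)$, let $X(h)\doteq\int h(r)\tau_r(X)\,\dd r\in\Alg$. Let $\Test$ be the space of functions whose Fourier transform lies in $C_c^\infty(\R)$. Such functions are entire, and we write $h^\beta(r)\doteq h(r+i\beta)$.

\begin{introdefinition}[Equilibrium states]\label{def:kms}
An \emph{equilibrium state} is a locally normal state $\sigma$ of $\Alg$ such that
\begin{equation}\label{eq:kms}
\sigma\big(A\,X(h)\big)=\sigma\big(X(h^\beta)\,A\big),\qquad A\in\Alg,\ h\in\Test,
\end{equation}
for every $X\in\Alg$.
\end{introdefinition}

This is the $(\tau,\beta)$-KMS condition in its integrated form \cite[Prop.~5.3.12]{BR97}. The case $A=\mathbf 1$ shows that equilibrium states are $\tau$-invariant.

\subsection{Approach to Equilibrium}

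Let $\rho_S$ be a translation-invariant state of the spins. Let $\rho_0$ be the product of $\rho_S$ with the state $\mu$ for every field, and let $\rho_t\doteq\rho_0\circ\tau_t$. Limit points are taken in the weak$^*$ topology, as $t\to+\infty$. They exist by compactness.

\begin{introtheorem}[Approach to equilibrium]\label{thm:main}
Let $d\geq1$ and $\beta\in(0,\infty)$, and assume \textup{(F)} and either \textup{(G1)} or \textup{(G2)}. For every translation-invariant $\rho_S$, every limit point of $(\rho_t)_{t\geq0}$ is a translation-invariant equilibrium state. In particular, if there is only one such state $\gamma$, then $\rho_t(A)\to\gamma(A)$ for all $A\in\Alg$.
\end{introtheorem}

\begin{proof}
Limit points are translation-invariant, since the $\rho_t$ are, and they are locally normal by Proposition~\ref{prop:entropy}(iii). They satisfy the hypothesis of Theorem~\ref{thm:closure}, by Proposition~\ref{prop:in} and Theorem~\ref{thm:out}.
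\end{proof}

No time average is taken. For chains, the limit can be identified.

\begin{introtheorem}[Thermalization of chains]\label{thm:chain}
Let $d=1$, under the assumptions of Theorem~\ref{thm:main}. There is exactly one equilibrium state $\gamma$. It is the limit, as $L\to\infty$, of the normal $\beta$-KMS states of the coupled systems in $[-L,L]$. For every translation-invariant $\rho_S$,
\[
\lim_{t\to\infty}\rho_t(A)=\gamma(A),\qquad A\in\Alg .
\]
\end{introtheorem}

\begin{proof}
See Theorem~\ref{thm:main} and Proposition~\ref{prop:unique}.
\end{proof}

\begin{example}[Models]
\leavevmode
\begin{enumerate}
\item[(i)] If $B_1,\dots,B_m$ generate $M_q$, then (G1) holds for \emph{every} interaction $\Phi$, by Schur's lemma. For qubits, two Pauli couplings suffice.
\item[(ii)] The dissipative Ising and XXZ models in a transverse field satisfy (G2).
\item[(iii)] The fields may be arbitrarily dilute. Group the spins of an XXZ chain, with non-zero hopping, into cells of $k\geq2$ spins, and regard each cell as a site. Couple only the first two spins of each cell, through $s^1$ and $s^2$. The Lie algebra is $\mathfrak{su}(2)\oplus\mathfrak{su}(2)$. Suppose that a $\delta_\Phi$-invariant algebra contains the observables of the spins $x-1$ and $x$. Then it contains $s^1_xs^2_{x+1}-s^2_xs^1_{x+1}$, which is read off from $\delta_\Phi(s^3_x)$, and hence the observables of the spin $x+1$. So (G1) holds, and Theorem~\ref{thm:chain} applies for every $k$.
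\end{enumerate}
\end{example}

\section{The Langevin Equation on the Lattice}\label{sec:dyn}

\subsection{Finite and Infinite Volume Dynamics}

Let $\Lambda$ be a finite subset of $\Z^d$, or a torus $\T_L\doteq(\Z/L\Z)^d$ with $L$ larger than twice the range of $\Phi$. We identify $\T_L$ with a box centred at the origin, and we measure distances in the supremum norm. Let $H_\Lambda$ be the spin Hamiltonian in $\Lambda$, and let $\tau^0$ be the free evolution of the fields, acting trivially on the spins. Set
\[
V_\Lambda\doteq H_\Lambda+\sum_jB_j\phi_j(g_j),\qquad V_\Lambda^\epsilon\doteq H_\Lambda+\sum_jB_j\,\epsilon^{-1}\sin\big(\epsilon\phi_j(g_j)\big),\quad\epsilon>0,
\]
where $j$ runs over the fields in $\Lambda$.

The Araki--Woods representation acts on a Fock space, with number operator $\mathcal N$. The operators $\tau^0_s(V_\Lambda)$ are $(\mathcal N+1)^{1/2}$-bounded and change $\mathcal N$ by at most one. Hence the Dyson series for
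\[
\partial_t\Gamma_t=i\,\Gamma_t\,\tau_t^0(V_\Lambda),\qquad\Gamma_0=\mathbf 1,
\]
converges on $\bigcap_{c>1}D(c^{\mathcal N})$, preserves this domain, and defines a unitary cocycle. Let $\Gamma^\epsilon_t\in\M_\Lambda$ be the cocycle of the bounded operator $V^\epsilon_\Lambda$. Duhamel's formula and the bound $|y-\epsilon^{-1}\sin\epsilon y|\leq\epsilon^2|y|^3$ give
\begin{equation}\label{eq:trunc}
\Gamma_t^\epsilon\to\Gamma_t\quad\text{strongly as }\epsilon\to0 .
\end{equation}
So $\Gamma_t\in\M_\Lambda$, and $\tau_t^\Lambda(A)\doteq\Gamma_t\tau^0_t(A)\Gamma_t^*$ is a $\sigma$-weakly continuous automorphism group of $\M_\Lambda$. We write $\tau^L$ for the dynamics of $\T_L$, and $\tau'$ for the dynamics with $\Phi=0$.

The dynamics $\tau'$ acts site by site, and $\tau^\Lambda$ is its perturbation by the bounded interaction $H_\Lambda$. The Lieb--Robinson theory with unbounded on-site terms \cite{NRSS09,NS14} therefore applies. It gives constants $C$ and $v$, independent of $\Lambda$, such that
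\begin{equation}\label{eq:LR}
\|[\tau^\Lambda_t(A),A']\|\leq C|Z|\,\|A\|\,\|A'\|\,e^{v|t|-\operatorname{dist}(Z,Z')},\qquad A\in\M_Z,\ A'\in\M_{Z'}.
\end{equation}
It also shows that, for local $A$, the limit $\tau_t(A)\doteq\lim_\Lambda\tau^\Lambda_t(A)$ exists in norm, uniformly for $t$ in compact sets. The limit is the same along boxes and along tori, and it extends to an automorphism group of $\Alg$.

\paragraph{Strong convergence.}
We represent $\Alg$ on the direct sum of the GNS spaces of all locally normal states, and strong convergence in $\Alg$ refers to this representation. The following facts hold because $\tau_t$ is a norm limit of the $\tau^\Lambda_t$. The automorphisms $\tau_t$ preserve local normality, and hence the strong convergence of bounded sequences. The map $t\mapsto\tau_t(X)$ is strongly continuous for every $X\in\Alg$. The strong integral $X(h)$ belongs to $\Alg$ for $h\in L^1(\R)$.

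For self-adjoint $Y,Y'\in\Alg$, Duhamel's formula gives
\begin{equation}\label{eq:duh}
\big\|e^{i(\phi_j(f)+Y)}-e^{i(\phi_j(f)+Y')}\big\|\leq\|Y-Y'\| .
\end{equation}
Approximating $Y$ by local observables, we see that $e^{i(\phi_j(f)+Y)}\in\Alg$.

\subsection{Asymptotic Fields}

For $f\in\D$, let $\kappa_f(r)\doteq2\Im\langle u_rf,g_j\rangle$, the label $j$ being understood. By (F), this is a Schwartz function. The next proposition is the lattice version of \cite[Theorems~2(iii) and~5]{Met26}.

\begin{proposition}[Bounded displacements]\label{prop:langevin}
Let $f\in\D$, and let $\Delta_j^t(f)\doteq\int_0^t\kappa_f(-s)\,\tau_s(B_j)\,\dd s$ for $t\in[-\infty,\infty]$.
\begin{enumerate}
\item[(i)] For every $t\in\R$,
\begin{equation}\label{eq:langevin}
\tau_t\big(W_j(u_{-t}f)\big)=e^{i(\phi_j(f)+\Delta_j^t(f))}.
\end{equation}
The same identity holds in finite volume, with $\tau^\Lambda$ in place of $\tau$ on both sides.
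\item[(ii)] As $t\to\pm\infty$, the operator \eqref{eq:langevin} converges in norm to
\[
W_j^\pm(f)\doteq e^{i(\phi_j(f)+\Delta_j^{\pm\infty}(f))}\in\Alg .
\]
Moreover, $\tau_r(W_j^\pm(f))=W^\pm_j(u_rf)$ for $r\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We have $i[\tau^0_s(V_\Lambda),\phi_j(f)]=\kappa_f(-s)B_j$. Differentiate $\Gamma_s\phi_j(f)\Gamma_s^*$ on the invariant domain above, which is a core for $\phi_j(f)$. This gives
\[
\Gamma_t\phi_j(f)\Gamma_t^*=\phi_j(f)+\int_0^t\kappa_f(-s)\tau^\Lambda_s(B_j)\,\dd s,
\]
which is \eqref{eq:langevin} in finite volume. The infinite-volume limit follows from \eqref{eq:duh}.

(ii) The convergence follows from \eqref{eq:duh}, since $\kappa_f$ is integrable. For the covariance, let $t\to\pm\infty$ in $\tau_r\tau_t(W_j(u_{-t}f))=\tau_{t+r}(W_j(u_{-t-r}u_rf))$.
\end{proof}

We call $W^-_j$ the incoming and $W_j^+$ the outgoing Weyl operators.

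\section{Entropy Estimates}\label{sec:entropy}

We write $S(\sigma|\sigma')\geq0$ for Araki's relative entropy, whose properties (S1)--(S4) are recalled in Appendix~\ref{app:entropy}. The reference state $\eta$ is the product of the normalized trace on the spins with the states $\mu$. In finite volume it is $\beta$-KMS for $\tau^0$.

\subsection{The Free Energy Density}

Restrict $\rho_0$ to the box identified with $\T_L$, and average it over the translations of the torus. Call the result $\rho^L$, and let $\rho_t^L\doteq\rho^L\circ\tau^L_t$. These states are invariant under the translations of $\T_L$. The sites close to the boundary of the box form a vanishing fraction of it. Therefore the norm convergence of the dynamics and the translation invariance of $\rho_0$ give
\begin{equation}\label{eq:torus}
\lim_{L\to\infty}\rho^L\big(\tau^L_t(A)\,\tau^L_{t'}(A')\big)=\rho_0\big(\tau_t(A)\,\tau_{t'}(A')\big)
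\end{equation}
for local $A,A'$ and fixed $t,t'$.

A \emph{band} is an interval $I=[1/p,p]$, where $p\geq2$ is an integer.

\begin{proposition}[Uniform bounds]\label{prop:entropy}
\leavevmode
\begin{enumerate}
\item[(i)] There is $c_0<\infty$ such that $S(\rho^L_t|\eta)\leq c_0L^d$ for all $t$ and $L$.
\item[(ii)] For every band $I$ there is $\nb\geq\max_I\nu$ such that $\rho^L_t(a_j^*(f)a_j(f))\leq\nb\|f\|^2$ for all $t$, $L$, $j$ and $f\in L^2(I)$.
\item[(iii)] Every limit point of $(\rho_t)_{t\geq0}$ is locally normal.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\sigma_t$ be the evolution of $\rho^L$ under the bounded perturbation $V^\epsilon\doteq V^\epsilon_{\T_L}$ of $\tau^0$, and let $U\doteq V^\epsilon-H_{\T_L}$. By (S4), the quantity $S(\sigma_t|\eta)+\beta\sigma_t(V^\epsilon)$ is finite and independent of $t$. Moreover, $S(\rho^L|\eta)\leq L^d\log q$, $\rho^L(U)=0$ and $\|H_{\T_L}\|\leq CL^d$. Hence
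\[
S(\sigma_t|\eta)\leq CL^d-\beta\sigma_t(U).
\]
The operator $U$ is a sum of one-site terms, and the fields in it commute with each other and with the spins. Since $|\epsilon^{-1}\sin\epsilon y|\leq|y|$, property (S3) gives
\[
-2\beta\sigma_t(U)\leq S(\sigma_t|\eta)+\log\eta(e^{-2\beta U})\leq S(\sigma_t|\eta)+L^d\sum_l\log\mu\big(e^{2\beta\|B_l\|\,|\phi(g_l)|}\big).
\]
The last sum is finite, because $\phi(g_l)$ is Gaussian in the state $\mu$. Thus $S(\sigma_t|\eta)\leq c_0L^d$, uniformly in $\epsilon$. Let $\epsilon\to0$, using \eqref{eq:trunc} and lower semicontinuity.

(ii) Let $Z$ be a cube whose side divides $L$. Superadditivity (S2) and translation invariance give
\begin{equation}\label{eq:localS}
S\big(\rho^L_t|_{\M_Z}\,\big|\,\eta|_{\M_Z}\big)\leq c_0|Z| .
\end{equation}
Let $f\in L^2(I)$ be a unit vector. In the state $\eta$, the operator $a_j^*(f)a_j(f)$ has a geometric law of ratio at most $e^{-\beta/p}$. Apply (S3) to bounded truncations of $\frac\beta{2p}a_j^*(f)a_j(f)$, and use \eqref{eq:localS} for one site. We obtain
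\[
\tfrac{\beta}{2p}\,\rho^L_t\big(a_j^*(f)a_j(f)\big)\leq c_0-\log(1-e^{-\beta/2p}).
\]

(iii) By \eqref{eq:localS} and \eqref{eq:binary}, every projection $E\in\M_Z$ other than $0$ and $\mathbf 1$ satisfies
\[
\rho_t^L(E)\leq\frac{c_0|Z|+\log2}{\log(1/\eta(E))} .
\]
This bound passes to $\rho_t$, by \eqref{eq:torus}, and then to the limit points. So these are countably additive on the projections of $\M_Z$. As $\M_Z$ acts on a separable space, they are normal on it.
\end{proof}

\subsection{Resetting Modes}

In this subsection we work in $\M\doteq\M_{\T_L}$, and we fix a band $I$. A \emph{mode} is a unit vector $e\in L^2(I)$ attached to one of the fields, whose label we suppress. The operators $W(ze)$, $z\in\C$, generate a type I factor $\mathcal F_e$. Hence $\M\cong\mathcal F_e\otimes\mathcal F_e^c$, where $\mathcal F_e^c$ is the relative commutant. The restriction $\eta_e$ of $\eta$ to $\mathcal F_e$ is the Gibbs state of $\omega_e\,a^*(e)a(e)$ at inverse temperature $\beta$, where $\omega_e\in I$ is defined by
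\[
\nu(\omega_e)=\langle e,\nu e\rangle .
\]
The \emph{reset} of $e$ is the slice map $E_e\doteq\eta_e\otimes\mathrm{id}$. Thus $\sigma\circ E_e$ is the product of $\eta_e$ with the restriction of $\sigma$ to $\mathcal F_e^c$. We call two modes orthogonal if they belong to different fields or are orthogonal vectors. The resets of orthogonal modes commute.

The first lemma says that a reset hardly affects an observable which almost commutes with the mode.

\begin{lemma}[Resetting one mode]\label{lem:one}
Let $\sigma$ be a normal state with $\sigma(a^*(e)a(e))\leq\nb$, where $\nb\geq\max_I\nu$. Let $O\in\M$ satisfy $\|[W(ze),O]\|\leq\lambda|z|$ for all $z\in\C$. Then
\[
|\sigma(O)-\sigma(E_eO)|\leq5\sqrt{\nb}\,\lambda .
\]
\end{lemma}

\begin{proof}
Let $a\doteq a(e)$. By assumption, $O$ preserves the domains of $\phi(e)$ and $\phi(ie)$, and its commutators with them have norm at most $\lambda$. Hence $\|[a,O]\|\leq\lambda$ and $\|[a^*,O]\|\leq\lambda$.

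Add an independent oscillator $b$ in the state $\eta_e$, and let $\psi$ be a vector representing $\sigma\otimes\eta_e$. The unitaries $e^{\theta(a^*b-b^*a)}$ commute with $N_0\doteq a^*a+b^*b$, and $\|N_0^{1/2}\psi\|^2\leq2\nb$. For $\xi\in D(N_0)$ and $\xi_\theta\doteq e^{\theta(a^*b-b^*a)}\xi$,
\[
\big|\partial_\theta\langle\xi_\theta,O\xi_\theta\rangle\big|=\big|\langle b\xi_\theta,[a,O]\xi_\theta\rangle+\langle\xi_\theta,[O,a^*]b\xi_\theta\rangle\big|\leq2\lambda\|\xi\|\,\|N_0^{1/2}\xi\| .
\]
Integrate over $[0,\pi/2]$, and let $\xi$ tend to $\psi$ along spectral truncations of $N_0$. At $\theta=\pi/2$ the two oscillators are exchanged, up to a sign under which $\eta_e$ is invariant. So the expectation of $O$ has become $\sigma(E_eO)$, and the difference is at most $\pi\sqrt{2\nb}\,\lambda$.
\end{proof}

The state $\eta$ is not a product over modes, because $\Upsilon$ has continuous spectrum. The second lemma shows that this costs little for modes which are narrow in frequency. Let $N\geq2p$ be a multiple of $p$. We divide $I$ into intervals $I_\alpha$ of length $1/N$, called \emph{cells}. There are at most $Np$ of them.

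\begin{lemma}[Resetting many modes]\label{lem:many}
Consider $M$ mutually orthogonal modes, each supported in one cell, and divide them into blocks numbered $1,\dots,K$. Let $\sigma$ be a normal state, and let $\sigma_b$ be obtained from $\sigma$ by resetting all the modes of the blocks $1,\dots,b$, with $\sigma_0\doteq\sigma$. Then
\[
\sum_{b=1}^K\|\sigma_{b-1}-\sigma_b\|^2\leq4S(\sigma|\eta)+C_I\,\frac M{N^2},
\]
where $C_I$ only depends on $I$ and $\beta$.
\end{lemma}

\begin{proof}
We may assume that $S(\sigma|\eta)<\infty$.

\emph{Step 1: reduction to finitely many oscillators.} For each field, choose a finite-dimensional subspace of $\mathcal Q$ which contains the selected modes, and which is a direct sum of subspaces of the $L^2(I_\alpha)$ and of $L^2(I^c)$. Let $P$ be the projection onto the direct sum of these subspaces over all fields. Together with the spins, they generate a type I factor $\M_P$, which is invariant under the resets. An increasing sequence of such factors generates $\M$. By Kaplansky's density theorem, the norm of a normal functional is the limit of the norms of its restrictions. By monotonicity of $S$, it thus suffices to prove the lemma on $\M_P$.

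\emph{Step 2: a product reference state.} For a matrix $\mathsf e>0$ on $\operatorname{Ran}P$, let $\eta[\mathsf e]$ be the product of the normalized trace on the spins with the density matrix $e^{-\dd\Gamma(\mathsf e)-F(\mathsf e)}$. Here
\[
F(\mathsf e)\doteq-\operatorname{Tr}\log(1-e^{-\mathsf e}).
\]
On $\M_P$, we have $\eta=\eta[\mathsf e]$ with $\mathsf e\doteq\log(1+\nu_P^{-1})$ and $\nu_P\doteq P\nu P$. Let $P_0$ be the projection onto the span of the selected modes, and set
\[
\nu_P'\doteq\sum_e\langle e,\nu e\rangle\,|e\rangle\langle e|+(P-P_0)\nu(P-P_0),\qquad\mathsf e'\doteq\log\big(1+(\nu_P')^{-1}\big).
\]
Then $\eta'\doteq\eta[\mathsf e']$ is the product of the states $\eta_e$ with a state of the remaining degrees of freedom.

The matrices $\nu_P$ and $\nu_P'$ are block diagonal with respect to the cells, and they agree outside $I$. On the cell $I_\alpha$, both have their spectrum in $\nu(I_\alpha)$, so that $\mathsf e$ and $\mathsf e'$ have their spectrum in $\beta I_\alpha$. It follows that $\|\mathsf e-\mathsf e'\|\leq\beta/N$ and $\|\nu_P-\nu_P'\|\leq C_I/N$. The compression of $\nu_P-\nu_P'$ to $\operatorname{Ran}(P-P_0)$ vanishes, so $\nu_P-\nu'_P$ has rank at most $2M$. A Lipschitz function of self-adjoint matrices is Lipschitz for the Hilbert--Schmidt norm. Therefore
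\begin{equation}\label{eq:HS}
\|\mathsf e-\mathsf e'\|_{\mathrm{HS}}^2\leq C_IM/N^2 .
\end{equation}

\emph{Step 3: change of reference state.} For $|s|\leq1$, the matrix $\mathsf e+s(\mathsf e'-\mathsf e)$ is at least $\beta/2p$ on the band, and it equals $\mathsf e$ outside. By (S3), $\sigma$ has a finite mean number of bosons on $\M_P$, hence a finite von Neumann entropy. Writing out the three relative entropies, we find
\[
S(\sigma|\eta')+S\big(\sigma\big|\eta[2\mathsf e-\mathsf e']\big)=2S(\sigma|\eta)+F(\mathsf e')+F(2\mathsf e-\mathsf e')-2F(\mathsf e).
\]
For a smooth function $G$ and self-adjoint matrices $Y,Y'$, one has $|\partial_s^2\operatorname{Tr}G(Y+sY')|\leq\sup|G''|\,\|Y'\|_{\mathrm{HS}}^2$, the supremum being taken over an interval that contains the spectrum. We apply this to the part of $F$ coming from the band. With \eqref{eq:HS} and the positivity of $S$, we get
\[
S(\sigma|\eta')\leq2S(\sigma|\eta)+C_IM/N^2 .
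\]

\emph{Step 4: chain rule.} By (S2), $S(\sigma_{b-1}|\eta')=S(\sigma_{b-1}|\sigma_b)+S(\sigma_b|\eta')$. Summing over $b$ and using Pinsker's inequality gives $\sum_b\|\sigma_{b-1}-\sigma_b\|^2\leq2S(\sigma|\eta')$.
\end{proof}

\section{The KMS Condition for the Asymptotic Fields}\label{sec:fields}

We show that every limit point of $(\rho_t)$ satisfies \eqref{eq:kms} for $X=W_j^\pm(f)$, $f\in\D$. Given $A\in\Alg$ and $h\in\Test$, the covariance in Proposition~\ref{prop:langevin}(ii) shows that the difference of the two sides of \eqref{eq:kms}, in the state $\rho_t$, is
\[
D^\pm(t)\doteq\int\Big[h(r)\,\rho_t\big(A\,W^\pm_j(u_rf)\big)-h^\beta(r)\,\rho_t\big(W^\pm_j(u_rf)\,A\big)\Big]\dd r .
\]
We shall twice use the following observation.
\begin{enumerate}
\item[(P)] Let $\sigma=\sigma'\otimes\sigma''$, where $\sigma'$ is a normal $\beta$-KMS state for a dynamics of the first factor. Then $\sigma$ satisfies \eqref{eq:kms} for that dynamics, for all $X$ in the first factor and all $A$ in the tensor product.
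\end{enumerate}
To see this, apply the KMS condition of $\sigma'$ to $X$ and $(\mathrm{id}\otimes\sigma'')(A)$.

\subsection{Incoming Fields}

\begin{proposition}[Incoming fields]\label{prop:in}
Every limit point of $(\rho_t)$ satisfies \eqref{eq:kms} for $X=W_j^-(f)$, for all $j$ and all $f\in\D$.
\end{proposition}

\begin{proof}
We have $\rho_t(A\,W_j^-(u_rf))=\rho_0(\tau_t(A)\,W^-_j(u_{t+r}f))$, and similarly for the opposite order. By \eqref{eq:duh},
\[
\big\|W^-_j(u_{t+r}f)-W_j(u_{t+r}f)\big\|\leq\|B_j\|\int_{t+r}^\infty|\kappa_f(s)|\,\dd s,
\]
which tends to $0$ as $t\to\infty$, for every $r$. If $W^-_j$ is replaced by $W_j$, then $D^-(t)$ vanishes, by (P) applied to $\rho_0$ and to the free evolution of the field $j$. Hence $D^-(t)\to0$ by dominated convergence.
\end{proof}

\subsection{Outgoing Fields}

\begin{theorem}[Outgoing fields]\label{thm:out}
Every limit point of $(\rho_t)$ satisfies \eqref{eq:kms} for $X=W_j^+(f)$, for all $j$ and all $f\in\D$.
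\end{theorem}

\begin{proof}
By translation invariance we take $j=(0,l)$. Limit points are locally normal, so both sides of \eqref{eq:kms} are $\sigma$-weakly continuous in $A\in\M_\Lambda$, and they are norm continuous in $A\in\Alg$. It therefore suffices to prove that $D^+(t)\to0$ when
\[
A=A_S\prod_{j'}W_{j'}(f_{j'}),\qquad A_S\in\Spin,\quad\|A_S\|\leq1,
\]
where the $f_{j'}$ belong to $\D$ and only finitely many are non-zero.

Fix a band $I$ containing the support of $f$, and let $N$ be as in Lemma~\ref{lem:many}. We prove that
\begin{equation}\label{eq:goal}
\limsup_{t\to\infty}|D^+(t)|\leq CN^{-1/2}.
\end{equation}
In this proof, $C$ only depends on the model and on $A$, $f$, $h$ and $I$. Given $N$, we choose in this order a spacing $R$, times $t_1<\dots<t_n$, a final time $T$ and a torus $\T_L$.

\emph{Step 1: emitted modes commute with later observables.} For $e\in\D$ and $y\in\Z^d$, define the seminorm
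\[
\lambda_y(e)\doteq2|\langle e,f_{(y,l)}\rangle|+C\int_0^\infty|\langle u_{-s}e,g_l\rangle|\,\min\{1,e^{vs-|y|}\}\,\dd s .
\]
We use \eqref{eq:langevin} on the torus, the bound \eqref{eq:LR}, and the inequality $\|[e^{iY},A]\|\leq\|[Y,A]\|$. For $C$ large enough, they give
\begin{equation}\label{eq:comm}
\big\|\big[W_{(y,l)}(zu_{-t}e),\tau^L_{-t}(A)\big]\big\|=\big\|\big[\tau^L_t\big(W_{(y,l)}(zu_{-t}e)\big),A\big]\big\|\leq|z|\,\lambda_y(e)
\end{equation}
for all $t\geq0$, $z\in\C$, $y\in\T_L$ and all large $L$. The function $s\mapsto\langle u_{-s}e,g_l\rangle$ decays faster than any power, and $\sum_y\min\{1,e^{vs-|y|}\}\leq C(1+s)^d$. Hence
\begin{equation}\label{eq:lambda}
\sum_{y\in\Z^d}\lambda_y(e)<\infty,\qquad\lim_{t\to+\infty}\sum_{y\in\Z^d}\lambda_y(u_{-t}e)=0 .
\end{equation}

\emph{Step 2: choice of the modes.} For each cell, choose a unit vector $e_\alpha\in\D$ supported in $I_\alpha$, in such a way that the coefficients $c_\alpha\doteq\langle e_\alpha,f\rangle$ satisfy
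\[
\Big\|f-\sum_\alpha c_\alpha e_\alpha\Big\|\leq\frac1N .
\]
This is achieved by normalizing a smooth cutoff of $f$ to $I_\alpha$, or by taking any $e_\alpha$ if $f$ vanishes there. By \eqref{eq:lambda}, there is an integer $R\geq1$ with $\sum_\alpha\sum_{|y|\geq R}\lambda_y(e_\alpha)\leq1/N$. Let $n\doteq NR^d$.

Choose times $0<t_1<\dots<t_n$ such that
\begin{equation}\label{eq:times}
|D^+(t_k)|\geq\limsup_{t\to\infty}|D^+(t)|-\frac1N,\qquad k=1,\dots,n .
\end{equation}
The gaps $t_{k+1}-t_k$ can be made as large as we wish. For large gaps, the vectors $u_{t_1}e_\alpha,\dots,u_{t_n}e_\alpha$ are almost orthonormal, by the Riemann--Lebesgue lemma. The Gram--Schmidt procedure turns them into orthonormal vectors
\[
e_{\alpha,k}=\sum_{i\leq k}c^\alpha_{ki}\,u_{t_i}e_\alpha\in\D,
\]
supported in $I_\alpha$, with $c^\alpha_{ki}\to\delta_{ki}$ as the gaps tend to infinity. By \eqref{eq:lambda}, we can fix the times so that, for every $k$,
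\begin{gather}
\max_\alpha\|e_{\alpha,k}-u_{t_k}e_\alpha\|\leq\frac1N,\label{eq:GS}\\
\sum_\alpha\Big(\sum_{i<k}\sum_{y\in\Z^d}\lambda_y(u_{-t_k}e_{\alpha,i})+\sum_{|y|\geq R}\lambda_y(u_{-t_k}e_{\alpha,k})\Big)\leq\frac2N.\label{eq:small}
\end{gather}

Let $T\geq t_n$, let $L$ be a large multiple of $R$, and let $\sigma\doteq\rho^L_T$. For $k\leq n$ and $x\in(R\Z/L\Z)^d$, the block $(k,x)$ consists of the modes $u_{-T}e_{\alpha,k}$ of the field $(x,l)$, where $\alpha$ runs over the cells. There are $K=n(L/R)^d=NL^d$ blocks, and at most $KNp$ modes. We number the blocks so that $k$ is non-decreasing, and we define $\sigma_b$ as in Lemma~\ref{lem:many}. That lemma and Proposition~\ref{prop:entropy}(i) give
\[
\frac1K\sum_{b=1}^K\|\sigma_{b-1}-\sigma_b\|^2\leq\frac{4c_0+C_I\,p}N .
\]
So there is a block $b=(k,x)$, depending on $T$ and $L$, such that
\begin{equation}\label{eq:good}
\|\sigma_{b-1}-\sigma_b\|\leq CN^{-1/2}.
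\end{equation}

\emph{Step 3: the KMS defect of this block is small.} Let $\omega_{\alpha,k}\in I_\alpha$ be the frequency $\omega_e$ of the mode $e=u_{-T}e_{\alpha,k}$. It does not depend on $T$. Let $A_x$ be the translate of $A$ by $x$, and set
\[
f_{k,r}\doteq\sum_\alpha c_\alpha e^{ir\omega_{\alpha,k}}e_{\alpha,k},\qquad X_r\doteq W_{(x,l)}(u_{-T}f_{k,r}),\qquad\widehat A\doteq\tau^L_{t_k-T}(A_x).
\]
For a normal state $\sigma'$ of $\M_{\T_L}$, define
\[
\mathsf D(\sigma')\doteq\int\big[h(r)\,\sigma'(\widehat AX_r)-h^\beta(r)\,\sigma'(X_r\widehat A)\big]\dd r .
\]
In the state $\sigma_b$, the block $b$ is independent of everything else. It is in the Gibbs state of oscillators with frequencies $\omega_{\alpha,k}$, and $X_r$ is the evolution of $X_0$ under these oscillators. By (P), $\mathsf D(\sigma_b)=0$. Hence $|\mathsf D(\sigma_{b-1})|\leq CN^{-1/2}$, by \eqref{eq:good}.

We now compare $\sigma_{b-1}$ with $\sigma$. A mode of an earlier block is a vector $u_{-T}e_{\alpha,i}$ of a field $(y,l)$, where either $i<k$, or $i=k$ and $y$ is at distance at least $R$ from $x$. Its Weyl operators commute with $X_r$. Apply \eqref{eq:comm}, translated by $x$, with $t=T-t_k$ and $e=u_{-t_k}e_{\alpha,i}$. It shows that $\widehat AX_r$ and $X_r\widehat A$ satisfy the hypothesis of Lemma~\ref{lem:one} for this mode, with
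\[
\lambda=\lambda_{y-x}(u_{-t_k}e_{\alpha,i}).
\]
Reset the earlier modes one at a time. A reset does not change the occupation number of an orthogonal mode, so Proposition~\ref{prop:entropy}(ii) applies at each stage. Summing the errors by means of \eqref{eq:small}, we get $|\mathsf D(\sigma)-\mathsf D(\sigma_{b-1})|\leq C/N$. Therefore
\begin{equation}\label{eq:Dsmall}
|\mathsf D(\sigma)|\leq CN^{-1/2}.
\end{equation}

\emph{Step 4: return to the infinite lattice.} As $\sigma$ is translation-invariant, we may set $x=0$ in $\mathsf D(\sigma)$. We have $|e^{ir\omega_{\alpha,k}}-e^{ir\omega}|\leq|r|/N$ on $I_\alpha$, and the cells do not overlap. With \eqref{eq:GS}, this gives
\[
\|f_{k,r}-u_{t_k+r}f\|\leq C(1+|r|)/N .
\]
Let $\Omega$ be the GNS vector of $\sigma$. For $f',f''\in L^2(I)$, the Weyl relations and Proposition~\ref{prop:entropy}(ii) yield
\[
\big\|\big(W_j(f')-W_j(f'')\big)\Omega\big\|\leq\big(\|f''\|+2\sqrt{\nb+1}\big)\|f'-f''\|,
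\]
and the same bound holds for the adjoints. So replacing $X_r$ by $W_j(u_{t_k+r-T}f)$ changes $\mathsf D(\sigma)$ by at most $C/N$. Call the resulting number $\mathsf D_k(T,L)$. It is built from the expectation
\[
\rho^L\Big(\tau^L_{t_k}(A)\;\tau^L_T\big(W_j(u_{t_k+r-T}f)\big)\Big)
\]
and from the same expectation in the opposite order. Let $L\to\infty$, using \eqref{eq:torus}, and then $T\to\infty$, using Proposition~\ref{prop:langevin}(ii). The displayed expression tends to $\rho_{t_k}(A\,W_j^+(u_rf))$. By dominated convergence,
\[
\lim_{T\to\infty}\lim_{L\to\infty}\mathsf D_k(T,L)=D^+(t_k),\qquad k=1,\dots,n .
\]
Fix $T$, and then $L$, so that $|\mathsf D_k(T,L)-D^+(t_k)|\leq1/N$ for all $k\leq n$. For the index $k$ found in Step~2, the bound \eqref{eq:Dsmall} gives $|D^+(t_k)|\leq CN^{-1/2}$. In view of \eqref{eq:times}, this proves \eqref{eq:goal}. Since $N$ is arbitrarily large, $D^+(t)\to0$.
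\end{proof}

\section{From the Asymptotic Fields to Equilibrium}\label{sec:kms}

\subsection{The Algebra of KMS Observables}

Fix a locally normal state $\sigma$, which is not assumed to be stationary. Let $\K$ be the set of those $X\in\Alg$ for which \eqref{eq:kms} holds.

\begin{lemma}[KMS observables]\label{lem:algebra}
$\K$ is a $\tau$-invariant unital $*$-subalgebra of $\Alg$. If a bounded sequence in $\K$ converges strongly to $X\in\Alg$, then $X\in\K$. In particular, $\K$ is norm closed, and it contains the von Neumann algebra generated by any subset of $\K\cap\M_\Lambda$.
\end{lemma}

\begin{proof}
The set $\K$ is a subspace containing $\mathbf 1$. It is $\tau$-invariant, because $\Test$ is invariant under translations. For the adjoint, take the complex conjugate of \eqref{eq:kms}, and note that $k\doteq\overline{h^\beta}$ ranges over $\Test$ and satisfies $k^\beta=\overline h$. The statement on sequences follows by dominated convergence.

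For products, let $X,Y\in\K$ and $h,k\in\Test$. The function
\[
Z_z\doteq X\big(h(\cdot-z)\big)\,Y\big(k(\cdot-z)\big),\qquad z\in\C,
\]
is entire and bounded on horizontal strips, and $Z_t=\tau_t(Z_0)$ for real $t$. Applying \eqref{eq:kms} first to $Y$ and then to $X$, we obtain
\[
\sigma(AZ_t)=\sigma(Z_{t-i\beta}A),\qquad A\in\Alg,\ t\in\R .
\]
Integrate this against a function in $\Test$ and shift the contour. It follows that $X(h)Y(k)=Z_0\in\K$. Now take $h=k=h_n\doteq nh_1(n\,\cdot)$, where $h_1\in\Test$ has integral one. Then $X(h_n)Y(h_n)\to XY$ boundedly and strongly, so $XY\in\K$.

The last assertion follows from Kaplansky's density theorem, since $\M_\Lambda$ acts on a separable space.
\end{proof}

\begin{theorem}[The asymptotic fields detect equilibrium]\label{thm:closure}
Assume \textup{(F)} and either \textup{(G1)} or \textup{(G2)}. Let $\sigma$ be a locally normal state which satisfies \eqref{eq:kms} for all $X=W^\pm_j(f)$, $f\in\D$. Then $\sigma$ is an equilibrium state.
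\end{theorem}

\begin{proof}
We show that $\K=\Alg$, using Lemma~\ref{lem:algebra} without further mention.

\emph{Step 1: increments of the coupling matrices.} Let $f\in\D$. By Duhamel's formula, the operators $(is)^{-1}\big(W_j^+(sf)W^-_j(sf)^*-\mathbf 1\big)$ are uniformly bounded. As $s\to0$, they converge strongly to
\[
\Delta^{+\infty}_j(f)-\Delta_j^{-\infty}(f)=B_j(k_f),\qquad k_f(s)\doteq\kappa_f(-s)=2\Im\int_0^\infty e^{is\omega}\,\overline{f(\omega)}\,g_j(\omega)\,\dd\omega .
\]
So $B_j(k_f)\in\K$. By (F), $\overline fg_j$ ranges over $\D$. Hence the $k_f$ are all the real functions whose Fourier transform lies in $C_c^\infty(\R\setminus\{0\})$. Their complex span is dense in the space of integrable functions with zero integral. Thus $B_j(k)\in\K$ whenever $k\in L^1(\R)$ and $\int k=0$. Taking $k=h_n(\cdot-t)-h_n$, with $h_n$ as in the previous proof, we get
\begin{equation}\label{eq:incr}
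\tau_t(B_j)-B_j\in\K,\qquad t\in\R .
\end{equation}

\emph{Step 2: dressed Weyl operators.} Let
\[
c(f)\doteq\int_0^\infty k_f(s)\,\dd s=2\Re\int_0^\infty\overline{f(\omega)}\,g_j(\omega)\,\omega^{-1}\,\dd\omega .
\]
Taking $k=\mathbf 1_{[0,\infty)}k_f-c(f)h_n$ in Step~1, we see that $Y\doteq\Delta_j^{+\infty}(f)-c(f)B_j$ belongs to $\K$. Trotter's formula then gives
\begin{equation}\label{eq:dressed}
W_j(f)\,e^{ic(f)B_j}=\operatorname*{s-lim}_{n\to\infty}\big(W^+_j(f/n)\,e^{-iY/n}\big)^n\in\K .
\end{equation}
Let $f_*\doteq i\chi g_j$, where $\chi\in\D$ is non-negative and non-zero. Then $c(f_*)=0$, so that $W_j(f_*)\in\K$. Moreover, $\kappa_{f_*}(0)=-2\int\chi|g_j|^2\neq0$.

\emph{Step 3: commutators.} We claim that, for $A\in\Spin$ and every $j$,
\begin{equation}\label{eq:rule}
\tau_t(A)-A\in\K\ \text{ for all }t\quad\Longrightarrow\quad[B_j,A]\in\K .
\end{equation}
The observable $A$ commutes with all Weyl operators. By \eqref{eq:langevin}, $\tau_t(A)$ therefore commutes with the unitary group generated by $\phi_j(f_*)+\Delta_j^t(f_*)$. It follows that
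\[
W_j(f_*)\tau_t(A)W_j(f_*)^*-\tau_t(A)=-i\int_0^1W_j(sf_*)\big[\Delta^t_j(f_*),\tau_t(A)\big]W_j(sf_*)^*\,\dd s .
\]
The left-hand side does not change if $\tau_t(A)$ is replaced by $\tau_t(A)-A$, so it lies in $\K$. The right-hand side, divided by $t$, is bounded and converges strongly to $-i\kappa_{f_*}(0)[B_j,A]$ as $t\to0$. This proves \eqref{eq:rule}. Its hypothesis holds for $A=B_{j'}$, by \eqref{eq:incr}, and for every $A\in\K\cap\Spin$.

We shall also use the Duhamel formula
\[
\tau_t(A)-\tau'_t(A)=\int_0^t\tau_s\big(\delta_\Phi(\tau'_{t-s}(A))\big)\,\dd s,\qquad A\in\Spin .
\]
As $\tau'$ does not enlarge supports, the integrand is uniformly bounded, and
\begin{equation}\label{eq:deriv}
t^{-1}\big(\tau_t(A)-\tau_t'(A)\big)\to\delta_\Phi(A)\quad\text{boundedly and strongly as }t\to0 .
\end{equation}

\emph{Step 4: the case \textup{(G1)}.} Let $\mathfrak g$ be the Lie algebra generated by the $iB_l$ at one site. By \eqref{eq:rule}, all their iterated commutators belong to $\K$, so $[\mathfrak g,\mathfrak g]\subset\K$. A Lie algebra of anti-Hermitian matrices is the sum of its centre and its derived algebra. The centre consists of scalars, so every $B_j$ belongs to $\K$. By \eqref{eq:dressed}, so does every $W_j(f)$, $f\in\D$.

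By \eqref{eq:trunc}, the cocycle which defines $\tau'$ in a finite volume lies in the von Neumann algebra generated by these operators, hence in $\K$. Thus $\tau'_t(A)\in\K$ for $A\in\K\cap\Spin$. By \eqref{eq:deriv}, the algebra $\K\cap\Spin$ is invariant under $\delta_\Phi$. Now (G1) gives $\Spin\subset\K$.

\emph{Step 5: the case \textup{(G2)}.} Here $\tau'_t(s^3_x)=s^3_x$. So \eqref{eq:incr} and \eqref{eq:deriv} show that $\K$ contains
\[
\delta_\Phi(s_x^3)=2\varepsilon s^2_x+A',\qquad A'\doteq i\sum_Z[\Phi'(Z),s^3_x] .
\]
For a large finite set $\Lambda$, the operator $A'$ commutes with $\sum_{y\in\Lambda}s^3_y$. By \eqref{eq:rule}, the commutator of this sum with $\delta_\Phi(s^3_x)$ lies in $\K$, and it equals $-4i\varepsilon s^1_x$. One more application of \eqref{eq:rule} gives $s_x^2\in\K$. Hence $\Spin\subset\K$, and \eqref{eq:dressed} gives $W_j(f)\in\K$ for all $f\in\D$.

In both cases, $\K$ contains a set of generators of every $\M_\Lambda$. Therefore $\K=\Alg$.
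\end{proof}

\subsection{Uniqueness of Equilibrium for Chains}

The dynamics $\tau$ is not norm continuous, so the uniqueness theorem of \cite{Ara75} does not apply verbatim. We adapt its proof.

\begin{proposition}[Chains]\label{prop:unique}
Let $d=1$, and suppose that an equilibrium state $\gamma$ exists. Then it is the only one. For every finite interval $\Lambda$, the dynamics $\tau^\Lambda$ has a unique normal $\beta$-KMS state $\gamma_\Lambda$, and $\gamma_\Lambda(A)\to\gamma(A)$ for all local $A$ as $\Lambda\uparrow\Z$.
\end{proposition}

\begin{proof}
We use the following facts about a $W^*$-dynamical system \cite[Sect.~5.3.2]{BR97}. On a factor there is at most one normal $\beta$-KMS state. If $\gamma$ is a faithful normal KMS state and $z\neq0$ is a central projection, then $\gamma(z\,\cdot)/\gamma(z)$ is a KMS state.

\emph{Step 1: comparison with finite volume.} Let $\gamma$ be any equilibrium state, with GNS representation $\pi$. The dynamics extends to a $\sigma$-weakly continuous group on $\pi(\Alg)''$, for which $\gamma$ is a faithful normal KMS state. Let $U_\Lambda$ be the sum of the terms $\Phi(Z)$ that cross the boundary of $\Lambda$. Since $d=1$, we have $w\doteq\sup_\Lambda\|U_\Lambda\|<\infty$.

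Perturb the dynamics by $-\pi(U_\Lambda)$. The perturbed dynamics acts on $\M_\Lambda$ as $\tau^\Lambda$: this is clear in every larger finite volume, and the Dyson series converge in norm as that volume grows. So the perturbed KMS state of (S4) restricts to a normal $\tau^\Lambda$-KMS state $\gamma_\Lambda$ of the factor $\M_\Lambda$. This state is unique, and in particular independent of $\gamma$. By (S4) and monotonicity, $S(\gamma_\Lambda|\gamma|_{\M_\Lambda})\leq2\beta w$. By \eqref{eq:binary},
\begin{equation}\label{eq:compare}
\gamma_\Lambda(E)\,\log\frac1{\gamma(E)}\leq2\beta w+\log2,\qquad E\in\M_\Lambda,\quad0\leq E\leq\mathbf 1 .
\end{equation}

\emph{Step 2: uniqueness.} Suppose that there are two distinct equilibrium states. Both are normal with respect to their average, so the average is not a factor state. A non-trivial central projection then yields two equilibrium states $\gamma'$ and $\gamma''$ with orthogonal central supports. By Kaplansky's theorem, for every $\epsilon\in(0,1)$ there is a local $E$ with
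\[
0\leq E\leq\mathbf 1,\qquad\gamma'(E)\leq\epsilon,\qquad\gamma''(\mathbf 1-E)\leq\epsilon .
\]
Apply \eqref{eq:compare} to $(\gamma',E)$ and to $(\gamma'',\mathbf 1-E)$, and add the results. We get $\log(1/\epsilon)\leq4\beta w+2\log2$, which is false for small $\epsilon$.

\emph{Step 3: thermodynamic limit.} Extend the $\gamma_\Lambda$ to states of $\Alg$, and consider a weak$^*$ limit point as $\Lambda\uparrow\Z$. It is locally normal, by \eqref{eq:compare}. It satisfies \eqref{eq:kms}, because $\tau^\Lambda_t\to\tau_t$ in norm on local observables. Hence it equals $\gamma$.
\end{proof}

\begin{remark}[Open problems]
\emph{Rates.} Our argument gives no rate of convergence. One would expect the rate to depend on the infrared behaviour of the $g_l$ and, when several phases coexist, on the initial state.

\emph{Inhomogeneous initial states.} Translation invariance serves to turn a bound on the free energy density into information at a given site. For stochastic Ising models in dimensions one and two, all stationary measures are Gibbs measures, without any such assumption \cite{HS77}. We do not know whether the analogous statement holds for \eqref{eq:H}.

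\emph{Shared fields.} We used the independence of the fields attached to different sites. Spins coupled to one common field are not covered.
\end{remark}

\appendix
\section{Relative Entropy}\label{app:entropy}

Let $\sigma$ and $\eta$ be normal states of a von Neumann algebra. For density matrices, Araki's relative entropy is $S(\sigma|\eta)=\operatorname{Tr}\sigma(\log\sigma-\log\eta)$. The following properties can be found in \cite[Chaps.~5 and~12]{OP93}. For (S4), see also \cite[Sect.~5]{DJP03}.
\begin{enumerate}
\item[(S1)] $S$ is invariant under automorphisms, decreases under restriction to a subalgebra, and is lower semicontinuous for the pointwise convergence of states. It satisfies Pinsker's inequality $\|\sigma-\eta\|^2\leq2S(\sigma|\eta)$.
\item[(S2)] On a tensor product, if $\sigma_1$ and $\sigma_2$ are the marginals of $\sigma$, then
\[
S(\sigma|\eta_1\otimes\eta_2)=S(\sigma|\eta_1\otimes\sigma_2)+S(\sigma_2|\eta_2)\geq S(\sigma_1|\eta_1)+S(\sigma_2|\eta_2).
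\]
\item[(S3)] For every bounded self-adjoint $Y$, one has $\sigma(Y)\leq S(\sigma|\eta)+\log\eta(e^Y)$. If $0\leq E\leq\mathbf 1$, the choice $Y=E\log(1/\eta(E))$ gives
\begin{equation}\label{eq:binary}
\sigma(E)\,\log\frac1{\eta(E)}\leq S(\sigma|\eta)+\log2 .
\end{equation}
\item[(S4)] Let $\eta$ be a faithful normal $\beta$-KMS state of a $W^*$-dynamical system, and let $V$ be a bounded self-adjoint element of the algebra. The dynamics perturbed by $V$ has a faithful normal $\beta$-KMS state $\eta^V$ such that, for all normal $\sigma$,
\[
S(\sigma|\eta^V)=S(\sigma|\eta)+\beta\sigma(V)+c_V,
\]
where $c_V$ is independent of $\sigma$ and $|c_V|\leq\beta\|V\|$. In particular, $S(\eta^V|\eta)\leq2\beta\|V\|$, and $S(\sigma|\eta)+\beta\sigma(V)$ is conserved by the perturbed dynamics.
\end{enumerate}

\end{document}
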